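\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[DIV=11]{typearea}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Her}{Her}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title{Pureness of Cuntz--Pimsner algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
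\keywords{Pure $C^*$-algebra; $C^*$-correspondence; Cuntz--Pimsner algebra; crossed product}

\begin{document}

\begin{abstract}
We prove that every relative Cuntz--Pimsner algebra $\OO(J,X)$ over a pure $C^*$-algebra $A$ is pure: it has strict comparison and its Cuntz semigroup is almost divisible. In particular, pureness passes to crossed products by arbitrary automorphisms. No topological freeness or Rokhlin condition is imposed on $X$. The algebra $A$ need not be simple, unital, separable or exact, and its quasitraces need not be traces.

We deduce a necessary and sufficient condition for pure infiniteness of these algebras and a dichotomy for the simple ones. Further applications concern $\mathcal Z$-stability and crossed products by solvable groups.
\end{abstract}

\maketitle

\section{Introduction}

The Cuntz--Pimsner algebra $\OO_X$ of a $C^*$-correspondence $X$ over $A$ \cite{Pim,Kat} and its relative versions $\OO(J,X)$ \cite{MuSo} include crossed products by automorphisms, endomorphisms and completely positive maps. A basic problem is to decide how much of their structure can be read off from $A$. For ideals the main tool is topological freeness. Carlsen, Kwa\'sniewski and Ortega \cite{CKO} developed it for general correspondences, obtained uniqueness and simplicity theorems, and named pure infiniteness criteria among the next goals.

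Pure infiniteness is the traceless case of Winter's \emph{pureness} \cite{Win}. A $C^*$-algebra is pure if its Cuntz semigroup is almost unperforated and almost divisible. The first condition is strict comparison of positive elements by quasitraces. For separable nuclear algebras, pureness has recently been shown to be equivalent to absorption of the Jiang--Su algebra $\mathcal Z$ \cite{OA2}, which is the regularity hypothesis of the classification theorem. Outside the nuclear case it is much weaker. For instance, $C^*_r(\mathbb F_2)$ is pure \cite{AGKP,APTV} but not $\mathcal Z$-stable.

Schafhauser, Tikuisis and White \cite{STW} ask when pureness passes to crossed products. Permanence results of this kind usually restrict the dynamics or the algebra. The pure infiniteness criteria of \cite{KM} use aperiodicity. The $\mathcal Z$-stability theorem of \cite{MS} uses strong outerness. That hypothesis has been removed for amenable actions on separable, simple, unital, nuclear, stably finite algebras \cite{OA4}. The nuclear dimension bounds for Cuntz--Pimsner algebras in \cite{BTZ} use finite Rokhlin dimension. For pureness itself, the closest work is \cite{ABMPS}, which treats certain crossed products of algebras $C(Y,D)$ and compact group actions with Rokhlin-type properties. See also \cite{SV} for function algebras and \cite{GR} for an approach through selflessness. We show that for a single correspondence no restriction is needed.

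\begin{thm}\label{main}
Let $X$ be a $C^*$-correspondence over a pure $C^*$-algebra $A$. Then the Toeplitz algebra $\TT_X$ and all relative Cuntz--Pimsner algebras $\OO(J,X)$ are pure. In particular, $A\rtimes_\al\Z$ is pure for every automorphism $\al$ of $A$.
\end{thm}

It follows that, in the separable case, $\OO(J,X)$ is purely infinite exactly when its quasitraces are trivial on the image of $A+\K(X)$ (Theorem~\ref{pi}). If $\OO_X$ is simple, it is stably finite or purely infinite. Pureness also passes to all twisted crossed products by solvable groups.

Takai duality reduces Theorem~\ref{main} to $B=A\rtimes_\al\Z$. There are three difficulties. A pure algebra may have no useful central sequences. Quasitraces are not assumed to be additive, so they cannot be used for moment estimates. Finally, without topological freeness $A$ need not detect the ideals of $B$. We meet the first two with a Euclidean algorithm that controls degrees. It yields comparison and divisibility in $B$ up to an error coming from $A$. For the third we show that, locally in the primitive ideal space, such errors can be placed below any given element of $B$. The extension theorem of Perera, Thiel and Vilalta \cite{PTV} then assembles the local statements.

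Here is the plan. Section~\ref{s:prel} contains preliminaries. Sections~\ref{s:orth} and~\ref{s:coef} show how to place elements of $A$ below elements of $B$. Section~\ref{s:rr} treats coefficient algebras of real rank zero, and Section~\ref{s:red} removes that assumption. The main theorem is proved in Section~\ref{s:main} and applied in Section~\ref{s:appl}. The theorems of the preprints \cite{OA1,OA2,OA3} are used only in Section~\ref{s:appl}.

\section{Preliminaries}\label{s:prel}

Ideals are closed and two-sided, and $\id{\,\cdot\,}$ denotes the generated ideal. We write $\Her(a)$ for the hereditary subalgebra generated by $a$, and $p_H$ for the open projection of a hereditary subalgebra $H$. An element $t$ is \emph{bounded below} on a projection $P$ if $Pt^*tP\ge cP$ for some $c>0$.

\subsection{The Cuntz semigroup}
We refer to \cite{APT} for $\Cu(C)$ and the relation $\ll$, and put $\infty x=\sup_n nx$. Functionals on $\Cu(C)$ correspond to lower semicontinuous $2$-quasitraces \cite{ERS}. The following facts are used throughout.
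\begin{itemize}
\item[(C1)] If $a\le b+\ep$ with $a,b$ self-adjoint, then $(a-\ep)_+\precsim b_+$. If $a\precsim b$ and $0\le d\in\Her((a-\ep)_+)$, then $d=v^*v$ with $vv^*\in\Her(b)$.
\item[(C2)] If $y'\ll y$, and $my\le z$ holds in a quotient of $C$, there is $y_1\in\Cu(C)$ such that $my_1\le z$ in $\Cu(C)$ and $y'\le y_1$ in the quotient. This is projectivity of the cone over $M_m$ \cite{Lor}.
\item[(C3)] If $x'\ll x\le y$, there is $w$ with $x'+w\le y\le x+w$. If $z'\ll z$ and $(n+1)z\le y$, there is $d$ with $z'+d\le y$ and $ny\le(n+1)d$. Both follow from axiom (O5) of \cite{APT}. For the second, take $z'\ll z''\ll z$ and $d$ with $z'+d\le y\le z''+d$ and $nz''\le d$.
\item[(C4)] Let $I$ be an ideal in a separable algebra $C$, and let $\infty_I$ be the largest element of $\Cu(I)$. Then $x\le y$ holds in $C/I$ if and only if $x\le y+\infty_I$. There is a largest element $x\wedge I$ of $\Cu(I)$ below $x$. The map $x\mapsto x\wedge I$ preserves sums, order and increasing suprema \cite[Theorems 2.4, 2.5]{APRT}.
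\end{itemize}

\subsection{Pure $C^*$-algebras}
The algebra $C$ is \emph{pure} if $(k+1)x\le ky$ implies $x\le y$, and for all $x'\ll x$ and $k\ge 1$ there is $w$ with $kw\le x$ and $x'\le(k+1)w$. One can then even arrange $kw\le x\le(k+1)w$ \cite[Proposition 7.3.7]{APT}. Pureness is Morita invariant and passes to hereditary subalgebras, quotients and inductive limits. We also need the following result, which rests on \cite{APTV}.

\begin{thm}[\cite{PTV}]\label{PTV}
An extension of pure $C^*$-algebras is pure. Every separable subalgebra of a pure $C^*$-algebra lies in a separable pure subalgebra.
\end{thm}

\subsection{Pureness up to an error}

\begin{defn}\label{upto}
Let $I$ be an ideal in $C$ and $z\in\Cu(C)$. We call $I$ \emph{pure up to $z$} if for all $x'\ll x$ in $\Cu(I)$, $y\in\Cu(C)$ and $k\ge1$:
\begin{itemize}
\item[(a)] $(k+1)x\le ky$ implies $x\le y+z$;
\item[(b)] there is $w\in\Cu(I)$ with $kw\le x+z$ and $x'\le(k+1)w+z$.
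\end{itemize}
\end{defn}

Fix a sequence $(z_n)$ in $\Cu(C)$. Let $\cJ$ be the closure of the set of $c\in\ell^\infty(C)$ such that, for some $N$, we have $[c_n^*c_n]\le Nz_n$ for large $n$. This is an ideal. Let $E(I)$ be the image of $\ell^\infty(I)$ in $\ell^\infty(C)/\cJ$. For positive matrices $a,b$ over $\ell^\infty(C)$, we have $a\precsim b$ modulo $\cJ$ if and only if
\begin{equation}\label{los}
\forall\ep>0\ \ \exists\delta>0,\,N:\qquad [(a_n-\ep)_+]\le[(b_n-\delta)_+]+Nz_n\quad\text{for large }n.
\end{equation}
Necessity follows from (C1). Conversely, \eqref{los} and (C1) give $(a_n-2\ep)_+=v_n^*v_n+w_n^*w_n$ with $v_nv_n^*\in\Her((b_n-\delta)_+)$ and $[w_n^*w_n]\le Nz_n$. Then $v$ is bounded, $w\in\cJ$ and $v^*v\le\delta^{-1}v^*bv$.

\begin{lem}\label{ext}
\textup{(i)} If $I$ is pure up to every $z_n$, then $E(I)$ is pure. In particular, $\ell^\infty(C)/c_0(C)$ is pure whenever $C$ is.

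\textup{(ii)} Let $C$ be separable, let $J\subseteq I$ be ideals, and suppose $nz_n\le z$ for all $n$. If $J$ is pure up to every $z_n$, and $I/J$ is pure up to the image of every $z_n$, then $I$ is pure up to $z$.
\end{lem}

\begin{proof}
(i). It suffices to consider classes of matrices over $E(I)$. If $(k+1)[a]\le k[b]$, then \eqref{los} gives $(k+1)[(a_n-\ep)_+]\le k([(b_n-\delta)_+]+Nz_n)$. By (a) and \eqref{los}, $a\precsim b$.

For divisibility, apply (b) to $[(a_n-2\ep)_+]\ll[(a_n-\ep)_+]$ to get $w_n$. Choose positive contractions $b_n$ with $[b_n]\le w_n$ and $[(a_n-3\ep)_+]\le(k+1)[(b_n-\frac12)_+]+z_n$. (We may assume $C$ stable, since $E(I)$ is a corner of $E(I\otimes\K)$.) By \eqref{los}, $k[b]\le[a]$ and $[(a-3\ep)_+]\le(k+1)[b]$.

(ii). By (C1), the ideal $\cJ$ formed in $C/J$ is the image of the one formed in $C$. Hence $E(I)/E(J)\cong E(I/J)$, and $E(I)$ is pure by (i) and Theorem~\ref{PTV}. Apply this to constant sequences, replacing $y$ by $y\wedge I$ in (a). Then use \eqref{los} at a coordinate $n\ge N$, where $Nz_n\le z$.
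\end{proof}

\section{Orthogonalization of hereditary subalgebras}\label{s:orth}

In this section $A$ is separable and pure. Let $K$ be a compact subset of the spectrum $\wh A$. A subalgebra or an element \emph{covers} $K$ if no $\pi\in K$ vanishes on it. A \emph{unit over $K$} is a positive contraction $d$ that acts as the identity on a hereditary subalgebra covering $K$. Then $\pi(d)$ has a fixed unit vector for each $\pi\in K$. When $\pi$ is understood we omit it, and call the elements of the range of $\pi(p_H)$ \emph{vectors of $H$}.

\begin{lem}\label{halve}
If a hereditary subalgebra $H$ and an element $d\ge0$ both cover $K$, then $H$ contains two orthogonal, Cuntz equivalent units $z,z'$ over $K$ such that $2[z]\ll[d]$ and $z^2=w^*w$ with $ww^*\in\Her(d)$.
\end{lem}

\begin{proof}
The algebra $H\cap\id d$ covers $K$. By compactness it contains $h\ge0$ covering $K$ with $[h]\le Ny$ for some $y\ll[d]$. Choose $b$ with $(2N+2)[b]\le[h]\le(2N+3)[b]$. Then $2[b]\le y$, and $(b-2\ep)_+$ covers $K$ for small $\ep$. Let $0\le f\le1$ vanish on $[0,\ep]$ and equal $1$ on $[2\ep,\infty)$. Use (C1) to place two orthogonal copies of $f(b)$ in $H$ and one in $\Her(d)$.
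\end{proof}

For purely infinite algebras the next proposition is essentially the main theorem of \cite{OA1}, and a shrinking argument of this type also appears in \cite{OA2}. Scaling elements \cite{BC} are used in \cite{OA1} as well, and we take from there the idea of passing to a graph in Step 2.

\begin{prop}\label{orth}
Let hereditary subalgebras $L,G$ cover compact sets $K_1,K_2$, respectively. For $c\in A$ and $\eta>0$ there are hereditary subalgebras $L'\subseteq L$ and $G'\subseteq G$, covering $K_1$ and $K_2$, with $\|p_{L'}cp_{G'}\|\le\eta$.
\end{prop}

\begin{proof}
For $H=\Her(a)$ and $t\in A$, put $k=a(\eta^2-t^*t)a$ and $H[t,\eta]=\Her(ak_+a)$. Then $\|tp_{H[t,\eta]}\|\le\eta$. Moreover, $\pi(H[t,\eta])\ne0$ if and only if $\|t\xi\|<\eta$ for some unit vector $\xi$ of $H$. So it is enough to find $G''\subseteq G$ covering $K_2$ such that
\begin{equation}\label{low}
\text{for each $\pi\in K_1$ there is a unit vector $\zeta$ of $L$ with }\|p_{G''}c^*\zeta\|<\eta.
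\end{equation}
Indeed, take a positive contraction $g\in G''$ acting as the identity on some $G'$ that covers $K_2$, and put $L'=L[gc^*,\eta]$.

\textbf{Step 1: the case $K_1=K_2=K$.} Write $L=\Her(d)$. By Lemma~\ref{halve} there is a positive contraction $z\in G$ with $2[z]\ll[d]$ that acts as the identity on a hereditary subalgebra $Z$ covering $K$. Let $I=\id{L[zc^*,\eta]}$. If $\pi(I)\ne0$, then \eqref{low} holds at $\pi$ for every $G''\subseteq Z$. It therefore suffices to find a suitable $G''$ inside the image of $Z$ in $A/I$, and take its preimage in $Z$.

So assume $I=0$. Then $\eta^2d^2\le dcz^2c^*d$, and hence $2[d]\le2[z]\le[(d-\ep)_+]$ for some $\ep>0$. Let $e=f(d)$, where $0\le f\le 1$ vanishes near $0$ and equals $1$ on $[\ep,\infty)$. By (C1) there are $s_1,s_2\in L$ with $s_i^*s_j=\delta_{ij}e$ and $es_i=s_i$. Then $V=s_1+(1-e)^{1/2}$ is an isometry with $V^*s_2=0$. The projection $P=1-VV^*\in L$ satisfies $d\precsim e\precsim P$, so it covers $K$.

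Take a unit $a\in Z$ over $K$. Put $t=Pca$ and $K_0=\{\pi:\|\pi(t)\|\ge\eta/2\}$. Choose orthogonal equivalent units $e_1,e_2$ over $K_0$ in $\Her((tt^*-\eta^2/16)_+)$, and put $g=P-e_1$ and $G''=Z[gc,\eta/2]$.

We check that $G''$ covers $K$. If $\pi\in K\setminus K_0$, a unit vector $\xi$ fixed by $a$ has $\|gc\xi\|<\eta/2$. If $\pi\in K_0$, a non-zero vector fixed by $e_1$ has the form $t\xi$, and then $a\xi\ne0$ and $gca\xi=0$. Finally, $g$ has a fixed unit vector $\zeta$ in every $\pi\in K$: either $\pi(e_1)=0$ and $\pi(g)=\pi(P)$, or $\pi(e_2)\ne0$. This vector satisfies \eqref{low}.

\textbf{Step 2: the general case.} By rescaling and iterating, it suffices to treat $\eta=0.9$ under the assumption $\|p_Lcp_G\|\le1$. Choose a unit $d\in L$ over $K_1$. By Lemma~\ref{halve} there are a positive contraction $a\in G$, acting as the identity on some $G_0$ that covers $K_2$, and a hereditary subalgebra $G_1\subseteq G$ orthogonal to $a$ with $a\in\id{G_1}$.

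Both $L$ and $G_1$ cover $K=\{\pi:\|\pi(dca)\|\ge0.1\}$. Step 1 gives $L_2\subseteq L$ and $G_2\subseteq G_1$ covering $K$ with $\|p_{L_2}cp_{G_2}\|\le0.1$. Choose a unit $l\in L_2$ over $K$ with $l^2=w^*w$ and $ww^*\in G_2$. Put $S=wca$.

Let $G''\subseteq G$ be the hereditary subalgebra generated by $(1+S)G_0(1+S)^*$. Its vectors are $\xi+S\xi$, where $\xi$ is a vector of $G_0$. Here $\xi\perp S\xi$ and $\|S\xi\|=\|lc\xi\|\le\|\xi\|$. So $G''$ covers $K_2$, and $\|S\xi\|\le2^{-1/2}$ when $\xi+S\xi$ is a unit vector. For such a vector,
\[
\|lc(\xi+S\xi)\|\le1.1\cdot2^{-1/2},\qquad\text{and}\qquad\|dc(\xi+S\xi)\|\le0.1+2^{-1/2}\ \text{ if }\pi\notin K.
\]
Both bounds are less than $0.9$. Thus \eqref{low} holds, with $\zeta$ fixed by $l$ if $\pi\in K$ and by $d$ otherwise.
\end{proof}

\section{Coefficients below elements of a crossed product}\label{s:coef}

In Sections~\ref{s:coef}--\ref{s:red}, $A$ is pure and $B=A\rtimes_\al\Z$, with $uau^*=\al(a)$. Replacing $(A,\al)$ by $(A\otimes\K,\al\otimes\mathrm{id})$, we form direct sums freely. Elements of $\Cu(A)$ keep their names in $\Cu(B)$. For self-adjoint $h\in B$ and a hereditary subalgebra $H\subseteq A$, we say that \emph{$h\ge1$ on $H$} if $p_Hhp_H\ge p_H$.

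The first lemma is a variant of Kishimoto's lemma \cite{Kis} that needs no outerness.

\begin{lem}\label{loc}
For $c\in B$ and $\ep>0$, every non-zero hereditary subalgebra $H_0\subseteq A$ contains a non-zero hereditary subalgebra $H$ with $\|p_H(sc-cs)p_H\|\le\ep\|s\|$ for all $s\in H$.
\end{lem}

\begin{proof}
The conclusion passes to smaller hereditary subalgebras, so we may assume $c=au^k$. Put $\beta=\al^k$. Let $\mu$ be the infimum of $\|p_Hcp_H\|$ over non-zero hereditary $H\subseteq H_0$. Choose $H$ with $\|p_Hcp_H\|\le\mu+\delta$, where $\delta$ is small. We may assume $\mu>0$.

Let $\varphi$ be a pure state of $H$, with support $p$. We claim that $\|pa\beta(p)\|\ge\mu$. Otherwise $\varphi(a\beta(p)a^*)<\mu^2$. By excision \cite{AAP} we can choose positive contractions $y$ and then $x$ in $H$ with $\varphi(x)=\varphi(y)=1$ and $\|xa\beta(y)a^*x\|<\mu^2$. For small $\kappa$, both $x$ and $y$ act almost as the identity on $H'=\Her((x+y-2+\kappa)_+)\ne0$. Then $\|p_{H'}cp_{H'}\|<\mu$, a contradiction.

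Let $\pi$ be an irreducible representation of $A$ with $\pi(H)\ne0$. By the claim, $\pi\circ\beta=\mathrm{Ad}\,W\circ\pi$ for a unitary $W$. Also, the compression $T$ of $\pi(a)W$ to the vectors of $H$ satisfies $|\langle T\xi,\xi\rangle|\ge\mu$ for unit vectors $\xi$. The numerical range is convex, so after changing the phase of $W$ we have $\operatorname{Re}T\ge\mu$. Hence $\|T-\mu\|^2\le(\mu+\delta)^2-\mu^2$.

For $x,s,y\in H$, the element $x(sc-cs)yu^{-k}$ of $A$ is mapped by $\pi$ to $\pi(x)[\pi(s),T]\pi(y)W^*$. This gives the estimate when $\delta$ is small.
\end{proof}

\begin{lem}\label{mix}
Let $h=h^*$ and $x_1,\dots,x_m$ be in $B$, with $\sum_jx_j^*hx_j\ge1$ on $H_0\ne0$. Then there are $s_j\in H_0$ such that $v=\sum_jx_js_j$ satisfies $v^*hv\ge1$ on a non-zero hereditary subalgebra of $H_0$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{loc} to all the elements $x_i^*hx_j$ in turn, with $\ep=1/(2m^2)$, to get $H_1\subseteq H_0$. By divisibility there are contractions $s_j\in H_1$ with $s_i^*s_j=\delta_{ij}g$, where $g$ acts as the identity on some hereditary $H\ne0$. Then $p_Hv^*hvp_H$ is within $1/2$ of $\sum_jp_Hx_j^*hx_jp_H$. Now rescale the $s_j$.
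\end{proof}

\begin{prop}\label{cover}
Let $A$ be separable, $b\in B_+$, $e\in A_+\cap\id b$ and $\ep>0$. Then there is $q\in\Cu(A)$ with $q\le[b]$ in $\Cu(B)$ and $(e-\ep)_+\in\id q$.
\end{prop}

\begin{proof}
Let $J$ be the ideal of $A$ generated by $\{h\in A_+:h\precsim b\}$. It is $\al$-invariant. Suppose $e\notin J$. Lemma~\ref{mix}, applied to $A/J$, gives $h\in A_+$ and $v\in B$ such that $\|h\|=1$ and $\|h-v^*bv\|<1/2$ modulo $J\rtimes\Z$. For a suitable member $f$ of an approximate unit of $J$ we get $((1-f)h(1-f)-\frac12)_+\precsim b$. This element is not in $J$, a contradiction. So $e\in J$.

By compactness, $\{\pi\in\wh A:\|\pi(e)\|\ge\ep\}$ lies in a union of compact sets $K_1,\dots,K_m$, where $K_i$ is covered by a hereditary subalgebra $H_i$ and $v_i^*bv_i\ge1$ on $H_i$ for some $v_i\in B$.

For $i\ne j$, approximate $v_i^*bv_j$ by a finite sum $\sum_k a_ku^k$. Apply Proposition~\ref{orth} in turn to each triple $H_i$, $a_k$, $\al^k(H_j)$. In this way we shrink the $H_i$ so that they still cover $K_i$ and $\|p_{H_i}v_i^*bv_jp_{H_j}\|\le1/(2m)$ for $i\ne j$. If $h_i$ is strictly positive in $H_i$, the row $V=(v_ih_i)_i$ satisfies $V^*bV\ge\frac12\operatorname{diag}(h_i^2)$. Take $q=\sum_i[h_i]$.
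\end{proof}

The next proposition takes the place of the uniqueness property of \cite{CKO}. Its first step is an analogue of incomparability of prime ideals in ring theory.

\begin{prop}\label{local}
Let $A$ be separable and let $J\subsetneq I$ be ideals in $B$. There is an ideal $I_1$, with $J\subsetneq I_1\subseteq I$, that has the following property. For every $z\in\Cu(B)$ with $I\subseteq\id z$ there is $q\in\Cu(A)$ such that
\[
I_1\subseteq\id q+J\qquad\text{and}\qquad q\wedge I_1\le z+\infty_J .
\]
\end{prop}

\begin{proof}
Let $P$ be a primitive ideal of $B$, and let $L\supsetneq P$ be an ideal. We claim that $L\cap A\not\subseteq P$. Suppose otherwise, and let $\gamma$ be the dual action. The $\gamma$-invariant ideal $\bigcap_t\gamma_t(L)$ is generated by $L\cap A$, so it lies in $P$.

If no $\gamma_t(L)$ lies in $P$, choose $0\le b_t\in\gamma_t(L)$ with $\|b_t+P\|=1$. Then $(b_t-\frac12)_+\in\gamma_s(L)$ for $s$ near $t$. By compactness of $\T$, a finite product of the ideals $\id{(b_t-\frac12)_+}$ lies in $P$. This is impossible, as $P$ is prime. So $\gamma_t(L)\subseteq P\subsetneq L$ for some $t$. But $\{t:\gamma_t(L)\subseteq L\}$ is a closed subsemigroup of $\T$, hence a group, and so $\gamma_t(L)=L$. This contradiction proves the claim.

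The functions $P\mapsto\|b+P\|$ are lower semicontinuous on the Baire space $\operatorname{Prim}(B/J)$. By separability they have a common point of continuity $P_0\in\operatorname{Prim}(I/J)$. The claim, applied to $I+P_0$, gives $a\in A_+$ and $f\in I$ with $\|a+P_0\|=1$ and $a-f\in P_0$.

Choose an open neighbourhood $U\subseteq\operatorname{Prim}(I/J)$ of $P_0$ on which $\|a-f+P\|<\frac14$ and $\|a+P\|>\frac12$. Let $I_1/J$ correspond to $U$, and put $N=\bigcap_{P\in U}P$. Then
\[
N\cap I_1=J,\qquad(a-\tfrac14)_+\in I+N,\qquad I_1\subseteq\id{(a-\tfrac12)_+}+J.
\]
If $I\subseteq\id z$, Proposition~\ref{cover} gives $q\le z+\infty_N$ with $(a-\frac12)_+\in\id q$. Now apply $\wedge\, I_1$.
\end{proof}

\section{Coefficient algebras of real rank zero}\label{s:rr}

In this section $A$ is pure, has real rank zero \cite{BP}, and is not assumed separable. A projection is \emph{$\al$-full} if it lies in no proper invariant ideal. We fix an $\al$-full projection $p$.

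The Murray--von Neumann monoid $V(A)$ has the refinement property \cite{Zha}. Every element of $\Cu(A)$ is a supremum of classes of projections, so $V(A)$ is almost divisible. Let $T$ be the compact, possibly empty, set of $\al$-invariant additive maps $\tau:V(A)\to[0,\infty)$ with $\tau(p)=1$. For a projection $Q\in A$ put $\wh Q(\tau)=\tau(Q)$, so that $\wh Q\in C(T)$. The letters $Q,R,S,s$ denote projections of the coefficient algebra.

\subsection{Ranks and kernels}

\begin{lem}\label{ind}
If $Q$ is $\al$-full and $\wh R<\wh Q$ on $T$, then $R\precsim Q$ in $B$.
\end{lem}

\begin{proof}
By refinement, equidecomposability under $\al$ is a congruence on $V(A)$. In the quotient monoid $[Q]$ is an order unit, and the states normalized at $[Q]$ are multiples of elements of $T$. Hence $(k+1)[R]\le k[Q]$ there for some $k$ \cite[Proposition 2.1]{OPR}. If the corresponding equidecomposition uses only $\al^i$ with $|i|\le N$, then for every $L$
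\[
(k+1)\sum_{j=1}^L[\al^j(R)]\le k\sum_{j=1-N}^{L+N}[\al^j(Q)]\qquad\text{in }V(A).
\]
Choose $x,y\in V(A)$ with $(L-1)x\le[R]\le Lx$ and $(L+2N)y\le[Q]\le(L+2N+1)y$. For large $L$, almost unperforation gives $\sum_{1}^L\al^j(x)\le\sum_{1-N}^{L+N}\al^j(y)$. In $\Cu(B)$ this reads $Lx\le(L+2N)y$.
\end{proof}

The following is a version, with degree bounds, of the Euclidean algorithm in Rieffel's stable rank estimate \cite{Rie}. Its last step is Higman's linearization trick.

\begin{lem}\label{euclid}
Let $t=\sum_{i=0}^du^it_i\in SBQ$ with $t_i\in A$, and let $L\ge1$ and $\ep>0$. There are $R$ and $r=\sum_{i=0}^Lr_iu^{-i}\in QBR$, with $r_i\in A$, such that $r$ is bounded below on $R$, $r^*t^*tr\le\ep r^*r$, and
\begin{equation}\label{rank}
\wh R\ge\wh Q-\wh S-\tfrac2L(\wh Q+d\wh S)-\ep .
\end{equation}
Suppose in addition that all unital corners of $A$ are $AW^*$-algebras on which a given $\tau\in T$ is normal. Then we can have $tr=0$, with \eqref{rank} holding at $\tau$.
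\end{lem}

\begin{proof}
First consider $t=t_0+ut_1\in SBP$. We repeatedly change $t$ and $P$, keeping a decomposition $P=P_{-1}\oplus P_0\oplus P_1$ such that $t$ is zero on $P_{-1}$, has degree $0$ on $P_0$, and has degree at most $1$ on $P_1$. Initially $P=P_1$. One round goes as follows.

By real rank zero, after an arbitrarily small perturbation we have $P_0=P_0'\oplus P_0''$, where $t$ is bounded below on $P_0'$ and zero on $P_0''$. Let $S_0\le S$ be the range projection of $tP_0'$. After a second perturbation $P_1=P_1'\oplus P_1''$, where $(S-S_0)t_0$ is bounded below on $P_1'$ and zero on $P_1''$. Thus $P_0'\oplus P_1'\precsim S$, and $t_0P_1''=tm$ for some $m\in P_0'AP_1''$.

Multiply $t$ on the right by the invertible element $P-m$. This removes the constant term on $P_1''$. Then multiply that column on the right by $u^{-1}$. The new decomposition is
\[
(P_{-1}\oplus P_0'')\ \oplus\ (P_0'\oplus\al(P_1''))\ \oplus\ P_1'.
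\]
In a round, $\wh P$ is unchanged and $\wh P_0+\wh P_1$ does not increase. The function $\wh P_0+2\wh P_1$ drops by $\wh{P_0''}+\wh{P_1''}\ge\wh P_0+\wh P_1-\wh S$. So after $L$ rounds $\wh P_0+\wh P_1\le\wh S+2\wh P/L$.

Let $R$ be the final $P_{-1}$, and let $r$ be the restriction to $R$ of the product of all the column operations. Then $r$ is bounded below, has degree at most $L$ in $u^{-1}$, and $\wh R\ge\wh P-\wh S-2\wh P/L$. Choose each perturbation small relative to the inverse of the operations preceding it. Then $t'r=0$ for some $t'$ as close as we like to the original $t$.

In the $AW^*$-case we do not perturb. Instead we discard from $P$ the spectral projection for $(0,\delta]$ of the modulus of the coefficient in question. By normality, the total loss in $\tau$ is as small as we like.

For general $d$, apply this to the map of degree one
\[
\tilde t(\xi,\xi_1,\dots,\xi_d)=(t_i\xi+u\xi_{i+1}-\xi_i)_{i=0}^d,\qquad\xi_0=\xi_{d+1}=0,
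\]
from $Q\oplus\bigoplus_{i=1}^d\al^{-i}(S)$ to $\bigoplus_{i=0}^d\al^{-i}(S)$. If $\zeta_0,\dots,\zeta_d$ are its components, then $t\xi=\sum_iu^i\zeta_i$ and $\xi_i=\sum_{j\ge i}u^{j-i}(t_j\xi-\zeta_j)$. So for sufficiently small perturbations, the $Q$-component of the resulting $r$ has all the stated properties.
\end{proof}

\begin{cor}\label{ker}
Let $\ep>0$ and $x,y\in\Cu(B)$, and let $s,s'$ be $\al$-full.
\begin{itemize}
\item[(i)] If $[Q]\le[S]+y$, there is $R$ with $[R]\le y$ and $\wh R\ge\wh Q-\wh S-\ep$.
\item[(ii)] If $j<n$ and $t\in s^{\oplus j}Bs^{\oplus n}$, there is $v\in(s^{\oplus n}\oplus s')Bs$ with $v^*v=s$ and $\|(t\oplus0)v\|<\ep$.
\item[(iii)] If $x+n[s]\le y+n[s]$ for some $n$, then $x\le y+3[s]$.
\end{itemize}
\end{cor}

\begin{proof}
Approximate any $t\in SBQ$ by a Laurent polynomial and multiply on the left by a power of $u$. For every $\delta>0$, Lemma~\ref{euclid} with large $L$ then gives $R$ and $r\in QBR$ with
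\[
r^*r=R,\qquad\|tr\|<\delta,\qquad\wh R\ge\wh Q-\wh S-\delta.
\]

(i). Write $y=[b]$ and $Q=t^*t+v^*bv$ with $t\in SBQ$. Then $r^*v^*bvr\ge(1-\delta^2)R$.

(ii). For small $\delta$ we have $s\precsim R\oplus s'$ by Lemma~\ref{ind}.

(iii). We show that $x+[s]\le y+[s]$ and $2[s]\le y$ imply $x\le y+[s']$. Applying this $n$ times, with $n[s']\le[s]$ and $y+2[s]$ in place of $y$, gives (iii).

Let $x'\ll x$. Represent $y$ by a Hilbert module $Y$ with a direct summand $s^{\oplus2}B$. On $Y\oplus sB$ there are two projections with range isomorphic to $sB$. One is the projection $e_0$ onto the last summand. The other, $e_1$, comes from (C1), and its complement dominates $x'$. By (ii) there is a third such projection $e_2$, with range in $Y\oplus s'B$, such that $e_1e_2$ is small. Equivalent, almost orthogonal projections are unitarily equivalent. So $e_0$ and $e_1$ are unitarily equivalent on $Y\oplus s'B\oplus sB$, and $x'\le y+[s']$.
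\end{proof}

\subsection{Comparison and divisibility}

The next proposition is the central step of the paper.

\begin{prop}\label{lower}
If $k[Q]\le ky$ in $\Cu(B)$ and $\ep>0$, there is $R$ with $[R]\le y$ and $\wh R>\wh Q-\ep$.
\end{prop}

\begin{proof}
For $\tau\in T$ put $\tau_*(y)=\sup\{\tau(R):[R]\le y\}$.

\textbf{Claim.} $\tau_*(ky)\le35k\,\tau_*(y)$ for all $y\in\Cu(B)$.

We first deduce the proposition. By Corollary~\ref{ker}(i), $\tau_*([R]+y)=\tau(R)+\tau_*(y)$. If $\tau_*(y)<\infty$, we can therefore write $y=[R]+y_1$ with $\tau_*(y_1)$ arbitrarily small. The Claim for $y_1$ then gives $\tau_*(ky)\le k\tau_*(y)$. Thus $\tau_*(y)\ge\tau(Q)$ for each $\tau\in T$.

If $[R_1],[R_2]\le y$, write $y=[R_1]+y_1$ and apply Corollary~\ref{ker}(i) to $[R_2]\le[R_1]+y_1$. For any $\delta>0$ this gives $[R]\le y$ with $\wh R\ge\max(\wh R_1,\wh R_2-\delta)$. Compactness of $T$ finishes the argument.

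\emph{Proof of the Claim.} Fix $\tau$, write $y=[b]$, and let $[Q]\le k[b]$ with $\tau(Q)>0$. By approximation there are a projection $P\in A$ and Laurent polynomials $h=h^*\in PBP$ and $x_1,\dots,x_k\in PBQ$ such that
\[
h\le PbP,\qquad\sum_jx_j^*hx_j\ge Q.
\]
Choose $L\ge8$ such that all their degrees lie in $[-L,L]$. Put $W=\bigoplus_{|i|\le2L}\al^{-i}(P)$. Let $\iota\in PBW$ be the row with entries $Pu^i$, and let $g=\iota^*h\iota$.

Let $\cA$ be the hereditary subalgebra of $\ell^\infty(A)$ generated by $A$, and let $\omega$ be a free ultrafilter. Let $\cN$ be the ideal generated by the projections $(R_n)\in\cA$ with $\lim_\omega\tau(R_n)=0$. The algebra $M=\cA/\cN$ is pure and has real rank zero, and both $\al$ and $\tau$ pass to it. On each unital corner of $A$, $\tau$ comes from a $2$-quasitrace \cite{BH}. So by \cite[Proposition 4.2]{Haa}, the unital corners of $M$ are finite $AW^*$-algebras on which $\tau$ is faithful and normal.

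Work in $M\rtimes\Z$. Call a projection $R\le W$ of $M$ \emph{good} if $RgR\ge cR$ for some $c>0$. Call $S\le W$ \emph{admissible} if $\tau(S)$ is the supremum of $\tau(R)$ over good $R\le S$. By normality and Zorn's lemma there is a maximal admissible $S$. Suppose that $\tau(S)<\tau(Q)/(34k)$.

The column $t=(S\iota^*hx_j)_{j=1}^k$ has degrees in $[-4L,4L]$. Apply the second part of Lemma~\ref{euclid} to $u^{4L}t$, with $d=8L$ and with a target projection of rank $k\tau(S)$. Since $\frac34\tau(Q)-17k\tau(S)>0$, we get $R_0\ne0$ and a polynomial $r$, bounded below on $R_0$, with degrees in $[-L,0]$ and $tr=0$.

Now $\sum_j(x_jr)^*h(x_jr)\ge r^*r$. Lemma~\ref{mix} gives $s_j\in M$ and a projection $R_1\ne0$ such that $v=\sum_jx_jrs_jR_1$ satisfies $v^*hv\ge R_1$. The degrees of $v$ lie in $[-2L,2L]$, so $v=\iota\tilde v$ with $\tilde v\in WMR_1$. Then $\tilde v$ is bounded below on $R_1$. Its range projection $R'\neq0$ is good, and $SgR'=0$. In particular $R'\not\le S$.

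If $R\le S$ is good, then $RgR'=0$. So $R\vee R'$ is good and equivalent to $R\oplus R'$. Since $\tau(S\vee R')\le\tau(S)+\tau(R')$, the projection $S\vee R'$ is admissible. This contradicts maximality.

Hence there is a good $R$ with $\tau(R)>\tau(Q)/(35k)$. Lift it to a projection $R\le W$ in $\cA$. Then $(cR-RgR)_+\in\cN\rtimes\Z$. Removing from $R$ a suitable projection of $R\cN R$, we get $RgR\ge\frac c2R$ in $\cA\rtimes\Z$. Every coordinate $R_n$ then satisfies $R_n\precsim h_+\precsim b$, and $\lim_\omega\tau(R_n)>\tau(Q)/(35k)$.
\end{proof}

\begin{prop}\label{rr}
Let $[s]\le[p]\le n[s]$ in $V(A)$, and let $x'\ll x\le[p]$ in $\Cu(B)$.
\begin{itemize}
\item[(a)] If $kx\le ky$, then $x'\le y+4[s]$.
\item[(b)] For every $k$ there is $w$ with $kw\le x+[s]$ and $x'\le kw+k[s]$.
\end{itemize}
\end{prop}

\begin{proof}
(a). Choose $w$ with $x'+w\le n[s]\le x+w$. Then $kn[s]\le k(y+w)$. By Proposition~\ref{lower} there is $[R]\le y+w$ with $\wh R>(n-1)\wh s$. By Lemma~\ref{ind}, $n[s]\le[R]+[s]$. Hence $x'+n[s]\le y+[s]+n[s]$, and Corollary~\ref{ker}(iii) applies.

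(b). For $m\ge3$ choose $s_m$ with $(m+1)[s_m]\le[p]\le(m+2)[s_m]$ in $V(A)$. Form $E=E(B)$ as in Section~\ref{s:prel}, using the sequence $([s_m])$. We show, by Lanczos tridiagonalization, that $pEp$ has real rank zero.

Fix $m$, a self-adjoint $h\in pBp$, and $\eta=m^{-2}$. Choose $P\le p$ equivalent to $s_m^{\oplus m}$, such that $p-P$ dominates $m$ orthogonal $\al$-full projections of $A$. We call these \emph{spare}. By Corollary~\ref{ker}(iii), $[p-P]\le5[s_m]$. Start with $h_1=PhP$ and a projection $e_1\le P$ equivalent to $s_m$.

Suppose that $h_j$ and orthogonal projections $e_1,\dots,e_j\sim s_m$ have been constructed, where $j\le m-2$, all supported under $P$ and $j-1$ spare projections. Put $t=(p-e_1-\dots-e_j)h_je_j$. By Corollary~\ref{ker}(ii), using one new spare projection, and after a small correction, there is $v$ with
\[
v^*v=e_j,\qquad(e_1+\dots+e_j)v=0,\qquad\|t^*v\|<\eta/2.
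\]
Then $t+\eta v$ is bounded below on $e_j$. Let $e_{j+1}$ be its range projection, and put $h_{j+1}=h_j+\eta(v+v^*)$. Note that $h_{j+1}e_i=h_je_i$ for $i<j$.

The final element $h'$ is within $2/m$ of $PhP$. For $i\le m-2$ it maps $e_i$ into $e_1+\dots+e_{i+1}$, and $e_{i+1}h'e_i$ is bounded below on $e_i$. So $h'$ is bounded below on $F=e_1+\dots+e_{m-2}$. For small $\delta>0$ it follows that
\[
[(\delta p-|h'|)_+]\le[p-F]\le7[s_m],
\]
the last step by Corollary~\ref{ker}(iii).

Now let $h=(h^{(m)})$ represent a self-adjoint element of $pEp$. Do this in each coordinate, with constants $\delta_m\to0$. The elements $h'$ still represent $h$. Apply to them functions that rise from $0$ to $1$ on $[0,\delta_m/2]$. The result is a projection $e\in pEp$ commuting with $h$, with $eh\ge0\ge(p-e)h$. So $h+\ep(2e-p)$ is invertible for all $\ep>0$, and $pEp$ has real rank zero.

Choose $a\in(pBp)_+$ and $\ep>0$ with $x'\le[(a-2\ep)_+]$ and $[a]\le x$. There is a projection $f\in pEp$ with $(a-\ep)_+\precsim f\precsim a$, and $[f]\le n[s]$. Refinement in $V(pEp)$ and induction on $n$ give elements $c_i$ with
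\[
[s]=\sum_{i=0}^nc_i,\qquad[f]=\sum_{i=0}^nic_i.
\]
For $w=\sum_i\lfloor i/k\rfloor c_i$ we have $kw\le[f]\le kw+(k-1)[s]$. Return to $B$ by \eqref{los}, noting that $N[s_m]\le[s]$ for large $m$.
\end{proof}

\section{Pureness up to a coefficient}\label{s:red}

We remove the real rank assumption by dividing out the infinitesimal elements of a sequence algebra. The staggered cut-offs below follow \cite{DT}. For real rank zero of tracial sequence algebras of simple algebras, compare \cite{FL}.

\begin{prop}\label{tracial}
Let $A$ be separable and pure, and let $q\in\Cu(A)$. Then the ideal $\id q$ of $B$ is pure up to $q$.
\end{prop}

\begin{proof}
By (C4) we may replace $A$ by the invariant ideal generated by $q$. Choose $q_i\in\Cu(A)$ with $6q_0\le q\le7q_0$ and $2q_{i+1}\le q_i\le3q_{i+1}$. Put $e=\sum_{i\in\Z}\al^i(q_{|i|})$. Then $e$ is full in $A$ and $\al^{\pm1}(e)\le3e$. In $\Cu(B)$ we have $2e\le6q_0\le q$.

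Call a sequence $(y_i)$ in $\Cu(A)$ \emph{bounded} if $y_i\le Ne$ for some $N$ and all $i$. Call it \emph{negligible} if, for each $n$, we have $ny_i\le e$ for large $i$. By almost unperforation, it is negligible as soon as $n_iy_i\le Ne$ with $n_i\to\infty$.

Let $\cA$, respectively $\cN$, consist of all $c\in\ell^\infty(A)$ such that $([(|c_i|-\ep)_+])_i$ is bounded, respectively negligible, for every $\ep>0$. These are $\al$-invariant ideals, with $c_0(A)\subseteq\cN\subseteq\cA$, and $\cA$ contains the constant sequences. The algebra $D=\cA/\cN$ is pure by Lemma~\ref{ext}(i).

\textbf{Claim 1.} For $a\in D_+$ and $\ep>0$ there is a projection $f\in\Her(a)$ with $(a-\ep)_+\precsim f$.

Lift $a$ to $(a_i)$. Choose $c_i\ge0$ and $\delta_i>0$ with
\[
i[c_i]\le[(a_i-\ep/2)_+],\qquad[(a_i-\ep)_+]\le(i+1)[(c_i-\delta_i)_+].
\]
Then $([c_i])$ is negligible. Let $g_1,\dots,g_i$ be functions that rise from $0$ to $1$ on disjoint subintervals of $(0,\delta_i)$, and put $f_i=\bigoplus_jg_j(c_i)$. We have
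\[
[f_i-f_i^2]\le[c_i],\quad[f_i]\le[(a_i-\ep/2)_+],\quad[(a_i-\ep)_+]\le[(f_i-\tfrac12)_+]+[c_i].
\]
So $(f_i)$ defines a projection $f\in D$, and $(a-\ep)_+\precsim f\precsim a$ by \eqref{los}. Move it into $\Her(a)$ by (C1).

\textbf{Claim 2.} $D$ has real rank zero.

Let $a\in D_+$ have a positive lift $(a_i)$. Put $b=(a-\ep)_+$ and $b_i=(a_i-\ep)_+$, so that $[b_i]\le Ne$. Starting with $F_0=0$, use Claim 1 to choose projections $f_{n+1}$ and $F_{n+1}=F_n+f_{n+1}$ in $\Her(b)$ with
\[
b^{(n)}=(1-F_n)b(1-F_n),\qquad f_{n+1}\in\Her(b^{(n)}),\qquad(b^{(n)}-\ep)_+\precsim f_{n+1}.
\]
The classes $[(b^{(n)}-\ep)_+]$ decrease, so $n[(b^{(n)}-\ep)_+]\le[F_n]\le[b]$. Lift $F_n$ to positive contractions $F_{n,i}\in\Her(b_i)$. For fixed $n$ and large $i$,
\[
n[(F_{n,i}-F_{n,i}^2-\tfrac1n)_+]\le e,\qquad n[((1-F_{n,i})b_i(1-F_{n,i})-\ep-\tfrac1n)_+]\le(N+1)e.
\]
If $n(i)\to\infty$ slowly enough, then $(F_{n(i),i})$ defines a projection $F\in\Her(a)$ with $\|(1-F)a(1-F)\|\le2\ep$. This proves Claim 2 by \cite{BP}.

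Let $D_0$ be the ideal of $D$ generated by the image of $A$. The image of $e$ is full in it. Take $x'\ll x_1\ll x_2\ll x$ in $\Cu(B)$. For condition (a) of Definition~\ref{upto}, take also $y_1\ll y$ with $kx_2\le ky_1$.

In $D_0\rtimes\Z$, both $x_2$ and $y_1$ lie below the class of a projection $p\in D_0$. Choose $s$ with $[s]\le[p]\le n[s]$ for some $n$, and $(k+4)[s]\le e$. Apply Proposition~\ref{rr} to the invariant ideal generated by $p$. In $\Cu(D\rtimes\Z)$ we get, in the two cases,
\[
x_1\le y+e,\qquad\text{respectively}\qquad kw\le x+e,\quad x_1\le kw+e.
\]
Lift $w$ to $\Cu(\cA\rtimes\Z)$. Since $\cN$ contains an approximate unit for $\cN\rtimes\Z$, there are $w'\ll w$ and $\nu=[(c-\ep)_+]$, with $c\in\cN_+$, such that in $\Cu(\cA\rtimes\Z)$
\[
x'\le y+e+\nu,\qquad\text{respectively}\qquad kw'\le x+e+\nu,\quad x'\le kw'+e+\nu.
\]
Evaluate at a coordinate $i$ with $\nu_i\le e$, and use $2e\le q$.
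\end{proof}

\section{The permanence theorem}\label{s:main}

\begin{thm}\label{Z}
If $A$ is pure, then $A\rtimes_\al\Z$ is pure for every automorphism $\al$.
\end{thm}

One more lemma is needed, in order to divide the errors.

\begin{lem}\label{glimm}
Let $A$ be separable and pure, and let $B=A\rtimes_\al\Z$. If $x\ll\infty z$ in $\Cu(B)$ and $n\ge1$, there is $z'$ with $nz'\le z$ and $x\ll\infty z'$.
\end{lem}

\begin{proof}
Fix an ideal $I$ of $B$. Consider the ideals $J\subseteq I$ for which the conclusion holds for all $n$, all $z$ generating $I$, and all $x\ll\infty_J$. By Zorn's lemma there is a maximal such $J$. Suppose $J\ne I$, and take $I_1$ from Proposition~\ref{local}. Let $z$ generate $I$ and let $x\ll\infty_{I_1}$.

Take $q$ as in Proposition~\ref{local}. Choose $q_1\in\Cu(A)$ with $2nq_1\le q\le(2n+1)q_1$, and put $y=q_1\wedge I_1$. Then $2ny\le z+\infty_J$ and $x\ll\infty y+\infty_J$. By (C2) there is $y_1$ with $2ny_1\le z$ and $x\ll\infty y_1+\infty_J$. So $x\ll\infty y_1'+x_1$ for some $y_1'\ll y_1$ and $x_1\ll\infty_J$.

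By (C3) there is $d$ with $ny_1'+d\le z\le2d$. Since $d$ generates $I$, there is $y_2$ with $ny_2\le d$ and $x_1\ll\infty y_2$. Then $z'=y_1'+y_2$ satisfies the conclusion. Thus $I_1$ has the same property as $J$, a contradiction. So $J=I$, and the lemma follows on taking $I=\id z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Z}]
By Theorem~\ref{PTV}, $A$ is a directed union of separable, pure, $\al$-invariant subalgebras. So we may assume that $A$ is separable and stable. Fix $x\in\Cu(B)$, and put
\[
I=\id x,\qquad\Sigma_x=\{z\in\Cu(B):x\ll\infty z\}.
\]

\textbf{Claim.} $I$ is pure up to every $z\in\Sigma_x$.

This property passes to closures of increasing unions of ideals, so some ideal $J\subseteq I$ is maximal with it. Suppose $J\ne I$, and take $I_1$ from Proposition~\ref{local}. For $z\in\Sigma_x$ take $q$ as in that proposition. By Proposition~\ref{tracial} and (C4), the ideal $\id q\cap I_1$ is pure up to $q\wedge I_1$.

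This ideal maps onto $I_1/J$, and $q\wedge I_1\le z$ modulo $J$. Hence $I_1/J$ is pure up to the image of $z$. (To lift the hypothesis of (a), add $\infty_J$ to $y$.) By Lemma~\ref{glimm}, for each $z\in\Sigma_x$ there are $z_n\in\Sigma_x$ with $nz_n\le z$. So Lemma~\ref{ext}(ii) shows that $I_1$ is pure up to every $z\in\Sigma_x$. This contradiction proves the Claim.

\emph{Almost unperforation.} Let $(k+1)x_0\le ky$ and $x\ll x_0$. Then $y\in\Sigma_x$. By Lemma~\ref{glimm} there are $z'\ll z$ in $\Sigma_x$ with $(k+2)z\le y$. By (C3) there is $d$ with $z'+d\le y$ and $(k+1)y\le(k+2)d$. Then $(k+1)^2x\le k(k+2)d$, and the Claim gives $x\le d+z'\le y$. Hence $x_0\le y$.

\emph{Almost divisibility.} Let $x'\ll x\ll x_0$ and $k\ge1$, and put $m=3k+2$. Choose $z\in\Sigma_x$ with $(3k+mk)z\le x_0$. The Claim gives $w$ with $mw\le x+z$ and $x'\le(m+1)w+z$. For $y=3w+z$ we have $x'\le(k+1)y$ and
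\[
mky\le3kx+(3k+mk)z\le(m-1)x_0.
\]
So $ky\le x_0$ by almost unperforation.
\end{proof}

\begin{cor}\label{circle}
If $\gamma$ is a circle action on a $C^*$-algebra $C$ and the fixed-point algebra $C^\gamma$ is pure, then $C$ is pure.
\end{cor}

\begin{proof}
Let $D=C\rtimes_\gamma\T$, and let $p_n$, $n\in\Z$, be the minimal projections of $C^*(\T)$. Each $p_nDp_n$ is isomorphic to $C^\gamma$, and these corners generate $D$ as an ideal. So $D$ is the closed sum of pure ideals, and it is pure by Theorem~\ref{PTV}. By Takai duality, $C\otimes\K\cong D\rtimes\Z$.
\end{proof}

Let $(j_A,j_X)$ be the universal $J$-covariant representation of $X$. As in \cite{CKO}, let $\K_n$ be the image of $\K(X^{\otimes n})$ in $\OO(J,X)$, and put $\F_n=\sum_{i=0}^n\K_i$. The fixed-point algebra of the gauge action is the core $\F=\overline{\bigcup_n\F_n}$.

\begin{proof}[Proof of Theorem~\ref{main}]
Every $\OO(J,X)$ is a quotient of $\TT_X$, so we may take $J=\{0\}$. The algebra $\K_n$ is Morita equivalent to an ideal of $A$. It is an ideal in $\F_n$ \cite[Lemma 7.4]{CKO}, and $\F_n/\K_n$ is a quotient of $\F_{n-1}$. By Theorem~\ref{PTV} every $\F_n$ is pure, and hence so is $\F$. Apply Corollary~\ref{circle}.
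\end{proof}

\section{Applications and examples}\label{s:appl}

\subsection{Pure infiniteness}
Call a functional \emph{trivial} on a subalgebra if it takes only the values $0$ and $\infty$ on the classes of its positive elements. By strict comparison \cite[Proposition 6.2]{ERS}, a pure algebra is purely infinite if and only if all its functionals are trivial. The uniqueness property is tested on the subalgebra $\F_1=j_A(A)+\K_1$ \cite[Lemma 6.2]{CKO}. The same subalgebra detects pure infiniteness.

\begin{thm}\label{pi}
Let $X$ be a countably generated $C^*$-correspondence over a separable pure $C^*$-algebra $A$. The following are equivalent:
\begin{enumerate}
\item $\OO(J,X)$ is purely infinite;
\item every functional on $\Cu(\OO(J,X))$ is trivial on $\F_1$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2). If (1) fails, then by Theorem~\ref{main} there are a functional $\lambda$ and a class $z$ with $0<\lambda(z)<\infty$. Write $\OO(J,X)\otimes\K=D\rtimes\Z$ as in Corollary~\ref{circle}. Apply Proposition~\ref{local} to the ideals $\id z\cap\ker\lambda\subsetneq\id z$. It gives $I_1$ and $q=[d]\in\Cu(D)$ such that the functional $\mu=\lambda(\,\cdot\wedge I_1)$ satisfies $0<\mu(q)<\infty$.

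Compressing $d$ by a suitable $p_n$ shows that $\mu$ is non-trivial on $\F$. By (C1) it is non-trivial on some $\F_n$ with $n\ge1$. Take the least such $n$, and $0\le c\in\F_n$ with $0<\mu([c])<\infty$.

Suppose $n\ge2$. For $\xi\in X$ the element $j_X(\xi)^*cj_X(\xi)$ lies in $\F_{n-1}$ and has finite value, so it lies in $\ker\mu$. Thus $c\K_1\subseteq\ker\mu$. Write $c=a+k$ with $a\in\K_0$ and $k\in\sum_{i\ge1}\K_i$, and let $(e_i)$ be an approximate unit of $\K_1$. Modulo $\ker\mu$ we have $c=\lim_ic(1-e_i)=\lim_ia(1-e_i)$. So $c\in\F_1+\ker\mu$, contrary to the choice of $n$. Hence $n=1$ and (2) fails.
\end{proof}

Purely infinite algebras are strongly purely infinite by \cite{OA1}, so condition (2) characterizes that property too.

\subsection{Simple and nuclear Cuntz--Pimsner algebras}

\begin{cor}
If $A$ is pure and $\OO_X$ is simple, then $\OO_X$ has strict comparison, and it is either stably finite or purely infinite.
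\end{cor}

\begin{proof}
On a simple algebra, a non-trivial functional is faithful and finite on projections. So if there is one, $\OO_X$ is stably finite. If there is none, it is purely infinite by Theorem~\ref{main}.
\end{proof}

This applies, for example, under the simplicity criterion \cite[Corollary 9.3]{CKO}. Some hypothesis on $A$ is necessary, because R\o rdam's simple nuclear algebra with a finite and an infinite projection is a crossed product by $\Z$ \cite{Ror}.

\begin{cor}
Let $A$ be separable, nuclear and pure, and let $X$ be countably generated. Then $\OO(J,X)$ is $\mathcal Z$-stable and has nuclear dimension at most one.
\end{cor}

\begin{proof}
The algebra is separable, nuclear \cite{Kat} and pure. By \cite{OA2}, a separable nuclear algebra is $\mathcal Z$-stable if its Cuntz semigroup is almost unperforated and, for all $x$ and $k$, contains $w$ with $kw\le x\le(k+1)w$. By \cite{OA3}, separable nuclear $\mathcal Z$-stable algebras have nuclear dimension at most one.
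\end{proof}

If in addition $A$ and Katsura's ideal $J_X$ satisfy the UCT, then so does $\OO_X$ \cite{Kat}. So $\OO_X$ falls under the classification theorem \cite{CGSTW} whenever it is simple and unital.

\subsection{Crossed products by solvable groups}

\begin{cor}
Every twisted crossed product of a pure $C^*$-algebra by a discrete solvable group is pure.
\end{cor}

\begin{proof}
Consider the class of groups whose full twisted crossed products preserve pureness. By the stabilization trick \cite{PR} it suffices to test ordinary actions. So the class contains $\Z$ and is closed under quotients and directed unions. By the decomposition theorem of \cite{PR} it is closed under extensions.
\end{proof}

\begin{ex}
Let $N$ be a normal subgroup of a discrete group $G$, with $G/N$ solvable. If $C^*_r(N)$ is pure, then so is $C^*_r(G)$. This applies to $N=\mathbb F_2$, whatever the action of $G$ on $N$, and whether or not $G$ is $C^*$-simple.
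\end{ex}

\end{document}
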